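\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage{url}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\mcW}{\mathcal{W}}
\newcommand{\mcQ}{\mathcal{Q}}
\newcommand{\mcS}{\mathcal{S}}
\newcommand{\mcT}{\mathcal{T}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mods}[1]{\,(\mathrm{mod}\,{#1})}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{On the exponent of distribution of the higher divisor functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a large values estimate for Dirichlet polynomials twisted by the
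characters modulo $q$, of length smaller than $q^{1/2}$. We deduce that the
divisor functions $d_5$ and $d_6$ have exponents of distribution $16/35$ and
$4/9$ in arithmetic progressions to arbitrary individual moduli, which improves
the exponents $9/20$ and $5/12$ obtained by Friedlander and Iwaniec in 1985.
For cube-free moduli the exponent $4/9$ holds for $d_k$ whenever $k\leq 9$.
\end{abstract}

\maketitle

\section{Statement of results}

\subsection{Preliminaries}

This paper concerns the distribution of the $k$-fold divisor function $d_k$ in
a single arithmetic progression. For $X\geq 1$ and coprime integers $a$ and
$q\geq 1$, put
\[
E_k(X;q,a)=\sum_{\substack{n\leq X\\ n\equiv a\mods q}}d_k(n)
-\frac{1}{\varphi(q)}\sum_{\substack{n\leq X\\ (n,q)=1}}d_k(n).
\]
We call $\theta$ an \emph{exponent of distribution} for $d_k$, for a given class
of moduli, if for every $\eps>0$ there is a $\delta>0$ such that
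\[
E_k(X;q,a)\ll_{k,\eps}\frac{X^{1-\delta}}{q}
\]
for all $q\leq X^{\theta-\eps}$ in that class and all $a$ coprime to $q$. When no
class is mentioned, all moduli are allowed. The following result was proved
in~\cite{FI}.

\begin{theorem}[Friedlander--Iwaniec]\label{thmFI}
The numbers $9/20$, $5/12$ and $8/(3k)$ are exponents of distribution for $d_5$,
for $d_6$, and for $d_k$ with $k\geq 7$, respectively.
\end{theorem}

For $k=2$ one has the classical exponent $2/3$ of Selberg and Hooley, and for
$k=4$ the exponent $1/2$ of Linnik. For $k=3$ there has been a series of
improvements (see \cite{FKM}), the latest being Sharma's exponent $8/15$ for
square-free moduli \cite{Sh}. For $k\geq 5$, the values in Theorem~\ref{thmFI}
are still the ones recorded as the best known in \cite[Table~1]{HV}. The
Lindel\"of hypothesis for Dirichlet $L$-functions would give $1/2$ for every $k$.

We do not reach $1/2$, but we replace $9/20$ by $16/35$ (Theorem~\ref{thm5}) and
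$5/12$ by $4/9$ (Theorem~\ref{thmk}). Both theorems are stated in
Subsection~\ref{appl}. They rest on a bound for the number of characters at
which a short sum can be large, which we describe first.

\subsection{Large values of short polynomials}

We write $F\lle G$ if $F\ll_\eps q^\eps G$ for every $\eps>0$. By a
\emph{polynomial of length} $N\geq 1$ we mean a function of the characters
$\chi$ modulo $q$ of the form
\[
A(\chi)=\frac{1}{N^{1/2}}\sum_{n\leq N}a_n\chi(n),\qquad |a_n|\leq 1.
\]
For $V>0$, let $R(A,V)$ be the number of $\chi$ modulo $q$ with
$|A(\chi)|\geq V$. By the divisor bound, if $j$ is fixed and $N\leq q$, then
$A^j=cB$, where $B$ is a polynomial of length $N^j$ and $1\leq c\lle 1$.
Orthogonality of characters gives
\begin{equation}\label{MV}
V^2R(A,V)\leq \sum_{\chi\mods q}|A(\chi)|^2\leq q+N.
\end{equation}
Our main tool is the following estimate.

\begin{proposition}\label{propshort}
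Let $q\geq 2$ be any integer and let $A$ be a polynomial of length $N$, where
$q^{1/4}\leq N\leq q$. For every $V>0$ we have
\begin{equation}\label{short}
R(A,V)\lle \frac{N^2}{V^4}+\frac{q^{3/4}N}{V^6}.
\end{equation}
\end{proposition}

The closest earlier result is due to Chen, Gupta and Li
\cite[Theorem~1.1]{CGL}, who carried over to Dirichlet characters the method of
Guth and Maynard \cite{GM}. In our normalization, for primitive characters and
polynomials supported on a dyadic interval of length $N\geq q^{2/3}$, their
bound is
\begin{equation}\label{CGL}
R(A,V)\lle \frac{N}{V^2}+\frac{q^{1/2}N+q^{4/3}}{V^4}.
\end{equation}
To compare, suppose that $q^{3/8}<N<q^{1/2}$. Applying \eqref{MV} to $A^2$ gives
$R(A,V)\lle qV^{-4}$. Huxley's estimate \cite{Hu}, applied to $A^2$, is stronger
than this when $V^2>N^{1/2}$, and \eqref{CGL}, applied to $A^2$, is stronger when
$V^2>\max(Nq^{-1/4},q^{1/6})$. The bound \eqref{short} is stronger as soon as
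$V^2>Nq^{-1/4}$, which is a wider range if $N<q^{5/12}$.

In one case of the proof of Theorem~\ref{thmk} we also need \eqref{CGL} for long
polynomials. It follows in a few lines from the lemma that gives
Proposition~\ref{propshort}, so we include a proof.

\begin{proposition}[Chen--Gupta--Li]\label{proplong}
Let $q\geq 2$ be any integer and let $A$ be a polynomial of length
$N\geq q^{5/6}$. For every $V>0$ we have
\[
R(A,V)\lle \frac{N}{V^2}+\frac{q^{1/2}N}{V^4}.
\]
\end{proposition}

\begin{remark}
We take two ideas from \cite{GM}: bounding an eigenvalue by a centred trace of
degree three, and estimating that trace by averaging over affine maps with small
coefficients. In \cite{GM} and \cite{CGL} the trace involves three copies of the
indicator function of the exceptional set of characters. Here we use two copies
of $|A|^2$ and one of $|A|^4$ instead. The Fourier transform of $|A|^2$ is
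supported on the sparse set of fractions $m/n$ modulo $q$ with $m,n\leq N$. Once
the fractions of small height have been separated, this sparsity removes the
term $q^{4/3}$ in \eqref{CGL}. No estimate for additive energy is needed.
\end{remark}

\subsection{Applications}\label{appl}

We begin with the smallest value of $k$ for which the exponent $1/2$ is not
known.

\begin{theorem}\label{thm5}
For every $\eps>0$ there is a $\delta>0$ such that
\[
E_5(X;q,a)\ll_\eps \frac{X^{1-\delta}}{q}
\]
for all $X\geq 1$, all integers $1\leq q\leq X^{16/35-\eps}$ and all $a$ coprime
to $q$.
\end{theorem}

For larger $k$ we obtain an exponent which is independent of $k$, as long as
character sums of length $X^{1/k}$ are known to cancel.

\begin{theorem}\label{thmk}
Let $k\geq 6$.
\begin{enumerate}
\item The number $\min(4/9,3/k)$ is an exponent of distribution for $d_k$. In
particular, $d_6$ has exponent $4/9$ and $d_7$ has exponent $3/7$.
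\item The number $\min(4/9,4/k)$ is an exponent of distribution for $d_k$ for
cube-free moduli. In particular, $d_7$, $d_8$ and $d_9$ have exponent $4/9$ for
these moduli.
\item Suppose that there is a $\sigma_0<1$ such that no Dirichlet $L$-function
vanishes in the half-plane $\Re s>\sigma_0$. Then $4/9$ is an exponent of
distribution for $d_k$, for every $k\geq 6$ and for all moduli.
\end{enumerate}
\end{theorem}

\begin{remark}
The hypothesis in (3), with $\sigma_0=7/8$, is the main assertion of the preprint
\cite{OAI}. We do not use it elsewhere. The terms $3/k$ and $4/k$ come from
Burgess's bounds. When they are at most $5/12$, the large values estimate of
\cite{Hu} is enough to reach them, so the new content of Theorem~\ref{thmk} lies
in the exponents larger than $5/12$.
\end{remark}

\begin{remark}
The numerical values can be read off from the case where all $k$ factors of $n$
have size $N=X^{1/k}$. One then has to show that $V^kR(A,V)$ is smaller than
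$N^{k/2}$ by a power of $q$, and the critical term in \eqref{short} is the
second. For $k=6$ it is acceptable when $N>q^{3/8}$, that is $q<X^{4/9}$. For
$k=5$, its geometric mean with $qV^{-4}$ is $q^{7/8}N^{1/2}V^{-5}$, which is
acceptable when $N>q^{7/16}$, that is $q<X^{16/35}$. In this balanced case,
\eqref{CGL} leads to the same threshold for $k=5$, but only to $3/7$ for $k=6$.
\end{remark}

\section{Correlation sums of the Fej\'er kernel}\label{secFejer}

Throughout this section, $q$ is an integer and $Y$ is a real number with
$1\leq Y\leq q/8$. We put
\[
G=(\Zz/q\Zz)^\times,\qquad H=\Bigl\lfloor\frac{q}{4Y}\Bigr\rfloor,\qquad
e_q(x)=\exp(2\pi ix/q),
\]
so that $H\geq 2$ and $q/8\leq HY\leq q/4$. Norms of functions on $G$ are taken
with respect to the counting measure. Consider the Fej\'er kernel and its
centred version,
\[
P(x)=\Bigl|\frac1H\sum_{0\leq m<H}e_q(mx)\Bigr|^2,\qquad
Q(x)=P(x)-\frac1H=\sum_{0<|m|<H}\frac{H-|m|}{H^2}\,e_q(mx).
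\]
We have $\sum_{x\bmod q}P(x)=q/H$, and
\begin{equation}\label{Pbounds}
P(x)\geq \frac12\quad (|x|\leq Y),\qquad
P(x)\ll\min\Bigl(1,\frac{Y^2}{x^2}\Bigr)\quad (0<|x|\leq q/2).
\end{equation}

The \emph{height} of $u\in G$ is
\[
h(u)=\min\bigl\{\max(|a|,|b|)\ :\ (a,b)\in\Zz^2\setminus\{(0,0)\},\
a\equiv ub\mods q\bigr\}.
\]
Clearly $h(u)=h(u^{-1})$. Moreover $h(u)<q$, so both entries of a minimal pair
$(a,b)$ are non-zero. We set $\kappa(u)=1/h(u)$ if $h(u)\leq H$, and
$\kappa(u)=0$ otherwise.

\begin{lemma}\label{lemheight}
For $u\in G$ and $1\leq N\leq Y$ we have
\begin{equation}\label{lattice}
\frac1N\,\#\{1\leq m,n\leq N: m\equiv un\mods q\}\ll \frac1H+\kappa(u).
\end{equation}
Furthermore,
\begin{equation}\label{kappa}
\|\kappa\|_1\lle H,\qquad \|\kappa\|_2\lle 1,\qquad
\max_{x\in G}\sum_{u\in G}\kappa(u)P(xu)\lle 1.
\end{equation}
\end{lemma}

\begin{proof}
The pairs $(m,n)$ with $m\equiv un \mods q$ form a lattice of covolume $q$, whose
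first minimum for the maximum norm is $h(u)$. It has no non-zero point in
$[-N,N]^2$ if $N<h(u)$, and $O(N/h(u)+N^2/q)$ such points otherwise. Since
$N/q\leq 1/H$ and $1/h(u)\leq 1/H+\kappa(u)$, this gives \eqref{lattice}.

For given $a$ and $b$, the congruence $a\equiv ub \mods q$ has at most $(b,q)$
solutions $u$. Hence the number of $u\in G$ with $h(u)\leq Z$ is at most
\[
\sum_{0<|a|,|b|\leq Z}(b,q)\leq 4d_2(q)Z^2,
\]
and the first two bounds in \eqref{kappa} follow by dyadic summation.

For the last bound, fix $x\in G$, and let $1\leq Z\leq H$ and $T\geq 1$. We count
the $u\in G$ with $h(u)\leq Z$ for which $xu\equiv n\mods q$ with
$|n|\leq\min(TY,q/2)$. A minimal pair $(a,b)$ for such a $u$ satisfies
\[
nb\equiv xa\mods q,\qquad 0<|nb|\leq \min(Tq,q^2).
\]
There are $O(Z)$ choices for $a$, then $O(T)$ choices for the integer $nb$, and
then $\lle 1$ choices for its divisor $n$, which determines $u$. The count is
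therefore $\lle ZT$. We now split dyadically according to the sizes of $h(u)$ and
$|n|$ and use \eqref{Pbounds}. The sum in \eqref{kappa} is then
$\lle\sum_{Z}\sum_{T}Z^{-1}T^{-2}\cdot ZT\lle 1$.
\end{proof}

We next estimate on average the correlation sums
\[
\Psi(u)=\sum_{t\in G}Q(t)Q(tu),\qquad \Phi(u,v)=\sum_{t\in G}Q(t)Q(tu)Q(tv).
\]
The bound \eqref{Phi} below is a form of the estimate for sums over affine
transformations in \cite{GM} and \cite{CGL}.

\begin{lemma}\label{lemcorr}
We have
\begin{equation}\label{Psi}
\sum_{u\in G}\Bigl(\frac1H+\kappa(u)\Bigr)|\Psi(u)|\lle Y.
\end{equation}
For any non-negative functions $F_1$, $F_2$ on $G$, we have
\begin{equation}\label{Phi}
\sum_{u,v\in G}F_1(u)F_2(v)|\Phi(u,v)|\lle
\|F_1\|_1\|F_2\|_1+Y\|F_1\|_2\|F_2\|_2.
\end{equation}
\end{lemma}

\begin{proof}
We expand $Q$ into additive characters and use the following bound for Ramanujan
sums:
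\[
\Bigl|\sum_{t\in G}e_q(nt)\Bigr|\leq\sum_{c\mid q}c\,\mathbf 1_{c\mid n}.
\]
All variables $m_i$ below satisfy $0<|m_i|<H$. For $c\mid q$, the congruence
$m_0+m_1u\equiv 0\mods c$ has at most $(m_1,c)q/c$ solutions $u$ modulo $q$.
Hence
\[
\sum_{u\in G}|\Psi(u)|\leq\frac{q}{H^2}\sum_{c\mid q}\sum_{m_0,m_1}(m_1,c)\lle q.
\]
Also $|Q|\leq P+1/H$, so \eqref{kappa} gives
\[
\sum_{u\in G}\kappa(u)|\Psi(u)|\leq
\sum_{t\in G}|Q(t)|\sum_{u\in G}\kappa(u)\Bigl(P(tu)+\frac1H\Bigr)
\lle\sum_{t\in G}|Q(t)|\leq\frac{2q}{H}.
\]
As $q/H\ll Y$, this proves \eqref{Psi}.

In the same way, the left-hand side of \eqref{Phi} is at most
$\sum_{c\mid q}\Sigma_c$, where
\[
\Sigma_c=\frac{c}{H^3}\sum_{m_0,m_1,m_2}\ \sum_{u,v\in G}F_1(u)F_2(v)\,
\mathbf 1_{c\,\mid\, m_0+m_1u+m_2v}.
\]
Fix a Schwartz function $w\geq 0$ with $w\geq 1$ on $[-1,1]$, whose Fourier
transform is supported in $[-1,1]$. We insert the weight $w(m_0/H)$, extend the
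sum to all $m_0\in\Zz$ by positivity, and apply the Poisson formula in the
variable $m_0$ only. With $\widetilde F_i(y)=\sum_{u\in G}F_i(u)e_q(yu)$, we get
\[
\Sigma_c\ll\frac1{H^2}\sum_{|\ell|\leq c/H}K_1(\ell)K_2(\ell),\qquad
K_i(\ell)=\sum_{0<|m|<H}\bigl|\widetilde F_i(m\ell q/c)\bigr|.
\]
The term $\ell=0$ contributes $O(\|F_1\|_1\|F_2\|_1)$. For $\ell\neq 0$, the
integer $y=m\ell q/c$ satisfies $0<|y|<q$, and each such $y$ arises from $\lle 1$
pairs $(m,\ell)$. By Cauchy's inequality and Parseval's identity,
\[
\sum_{0<|\ell|\leq c/H}K_i(\ell)^2\lle H\sum_{y\bmod q}|\widetilde F_i(y)|^2
=Hq\|F_i\|_2^2.
\]
So the terms $\ell\neq0$ contribute $\lle (q/H)\|F_1\|_2\|F_2\|_2$ to $\Sigma_c$.
Summing over $c\mid q$ gives \eqref{Phi}.
\end{proof}

\section{Large values of Dirichlet polynomials}

\subsection{A trace inequality}

We keep the notation of Section~\ref{secFejer}. For $f\in\ell^2(G)$, put
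$\widehat f(\chi)=\sum_{x\in G}f(x)\chi(x)$. The \emph{kernel} of a real-valued
function $g$ on the characters modulo $q$ is
\[
\gamma(u)=\frac1{\varphi(q)}\sum_{\chi\mods q}g(\chi)\overline{\chi}(u)
\qquad(u\in G).
\]
The convolution operator $(\Gamma f)(x)=\sum_{y\in G}\gamma(x/y)f(y)$ is
self-adjoint and multiplies $\widehat f(\chi)$ by $g(\chi)$. We have
$\gamma(u^{-1})=\overline{\gamma(u)}$ and
$\|\gamma\|_2^2=\varphi(q)^{-1}\sum_\chi g(\chi)^2$.

We say that $g$ is \emph{admissible} if $g\geq 0$ and
\begin{equation}\label{adm}
|\gamma(u)|\lle \frac1H+\kappa(u)\qquad (u\in G).
\end{equation}
If $A$ is a polynomial of length $N\leq Y$, then the kernel of $|A|^2$ is
\[
\gamma(u)=\frac1N\sum_{\substack{m,n\leq N,\ (mn,q)=1\\ m\equiv un\mods q}}
a_m\overline{a_n}.
\]
Thus $|A|^2$ is admissible by \eqref{lattice}, and its kernel satisfies
$\|\gamma\|_1\leq N$. In the next lemma, the implied constants may depend on
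those in \eqref{adm}.

\begin{lemma}\label{lemtrace}
Let $g$ and $g'$ be admissible, and let $\gamma$ be the kernel of $g$. Let
$U,U'>0$, and let $\mcW$ be a set of characters on which $U\leq g\leq 2U$ and
$g'\geq U'$. For every polynomial $B$ of length $Y$ we have
\begin{equation}\label{trace}
\frac1{\varphi(q)}\sum_{\chi\in\mcW}|B(\chi)|^2\lle
\frac1H+\frac1U+\Bigl(\frac{\mcT}{U^2U'}\Bigr)^{1/3},
\end{equation}
where
\[
\mcT=\frac YH\bigl(1+\|\gamma\|_2^2\bigr)+\|\gamma\|_1+\mcE,\qquad
\mcE=\frac{\|\gamma\|_1^2}{H}.
\]
If $g'=g$, the same bound also holds with $\mcE=q^{1/2}\|\gamma\|_2^3$.
\end{lemma}

\begin{proof}
Let $\gamma'$ be the kernel of $g'$. We write $\gamma=\gamma_0+\gamma_1$, where
$\gamma_0$ is the restriction of $\gamma$ to the elements of height at most $H$,
and likewise $\gamma'=\gamma'_0+\gamma'_1$. By \eqref{adm},
\begin{equation}\label{split}
|\gamma_0|,\,|\gamma_0'|\lle\kappa,\qquad |\gamma_1|,\,|\gamma_1'|\lle 1/H.
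\end{equation}
Let $\Gamma$, $\Gamma'$, $\Gamma_0$, $\Gamma_1$ be the convolution operators with
kernels $\gamma$, $\gamma'$, $\gamma_0$, $\gamma_1$. Let $\Pi$ be the orthogonal
projection which multiplies $\widehat f$ by the indicator function of $\mcW$.
These five operators commute, and they are self-adjoint since $h(u)=h(u^{-1})$.
We also regard $P$ and $Q$ as multiplication operators on $\ell^2(G)$.

\smallskip
\emph{Step 1: reduction to an eigenvalue.} Let $\Theta$ be the largest eigenvalue
of $P^{1/2}\Pi P^{1/2}$. We have $B=\widehat f$, where $f$ is supported on the
classes of the integers $1\leq n\leq Y$ and $\|f\|_2\leq 1$. By \eqref{Pbounds},
$f=P^{1/2}f^*$ with $\|f^*\|_2^2\leq 2$. The left-hand side of \eqref{trace}
equals $\|\Pi f\|_2^2$, which is at most $2\Theta$. It is therefore enough to
bound $\Theta$.

\smallskip
\emph{Step 2: reduction to a trace.} Let $f_0$ be a unit eigenvector for
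$\Theta$, and put $f_1=P^{1/2}f_0$ and $f_2=\Pi f_1$. Then $\|f_2\|_2^2=\Theta$
and $Pf_2=\Theta f_1$, so that $Qf_2=\Theta f_1-f_2/H$. Consider the operator
$M=P^{1/2}\Gamma_1Q\Pi$. Since $\Gamma_1$ commutes with $\Pi$, we have
\begin{equation}\label{Mf}
\langle Mf_2,f_0\rangle=\langle\Gamma_1Qf_2,f_1\rangle
=\Theta\langle\Gamma_1f_1,f_1\rangle-\frac1H\langle\Gamma_1f_2,f_2\rangle.
\end{equation}
We substitute $\Gamma_1=\Gamma-\Gamma_0$. As $g\geq 0$ everywhere and
$U\leq g\leq 2U$ on $\mcW$, we have
\[
\langle\Gamma f_1,f_1\rangle\geq U\Theta,\qquad
\langle\Gamma f_2,f_2\rangle\leq 2U\Theta.
\]
By \eqref{kappa} and \eqref{split},
$|\langle\Gamma_0f_2,f_2\rangle|\leq\|\gamma_0\|_1\Theta\lle H\Theta$. Using in
addition the inequality
\[
2|f_1(x)f_1(y)|\leq|f_0(x)|^2P(y)+|f_0(y)|^2P(x),
\]
we find that
\[
|\langle\Gamma_0f_1,f_1\rangle|\leq
\sum_{x\in G}|f_0(x)|^2\sum_{y\in G}|\gamma_0(y/x)|P(y)\lle 1.
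\]
Hence there is a number $L$ with $1\leq L\lle 1$ such that \eqref{Mf} is at least
\[
U\Theta\Bigl(\Theta-\frac2H-\frac LU\Bigr).
\]
If $\Theta\leq 4/H+2L/U$, then \eqref{trace} holds. Otherwise \eqref{Mf} is at
least $U\Theta^2/2$. It is also at most $\|M\|\Theta^{1/2}$, where $\|M\|$ is the
operator norm. Therefore
\begin{equation}\label{HS}
\frac{U^2\Theta^3}{4}\leq\tr(M^*M)=\tr(\Pi Q\Gamma_1P\Gamma_1Q)
\leq\frac1{U'}\tr(\Gamma'Q\Gamma_1P\Gamma_1Q).
\end{equation}
The last step holds because $\Gamma'-U'\Pi$ and $Q\Gamma_1P\Gamma_1Q$ are
positive semi-definite.

\smallskip
\emph{Step 3: estimation of the trace.} Since $P=Q+1/H$, the last trace in
\eqref{HS} equals
\[
\frac1H\tr(\Gamma'Q\Gamma_1^2Q)+\tr(\Gamma'Q\Gamma_1Q\Gamma_1Q).
\]
We show that both terms are $\lle\mcT$. The kernel $\gamma_1*\gamma_1$ of
$\Gamma_1^2$ is bounded in absolute value by $\|\gamma\|_2^2$. So \eqref{adm}
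and \eqref{Psi} give
\[
\frac1H\bigl|\tr(\Gamma'Q\Gamma_1^2Q)\bigr|
=\frac1H\Bigl|\sum_{u\in G}\gamma'(u)\,(\gamma_1*\gamma_1)(u^{-1})\,\Psi(u)\Bigr|
\lle\frac YH\|\gamma\|_2^2.
\]
For the second term, the substitution $(x,y,z)=(tu,t,tv)$ gives
\begin{align*}
\tr(\Gamma'Q\Gamma_1Q\Gamma_1Q)
&=\sum_{x,y,z\in G}\gamma'(x/y)\gamma_1(y/z)\gamma_1(z/x)Q(x)Q(y)Q(z)\\
&=\sum_{u,v\in G}\gamma'(u)\gamma_1(v^{-1})\gamma_1(v/u)\Phi(u,v).
\end{align*}
For non-negative functions $F_1,F_2,F_3$ on $G$ which are invariant under
inversion, put
\[
\mcS(F_1,F_2,F_3)=\sum_{u,v\in G}F_1(u)F_2(v)F_3(v/u)|\Phi(u,v)|.
\]
This is symmetric in $F_1,F_2,F_3$, because
$\Phi(u,v)=\Phi(v,u)=\Phi(u^{-1},v/u)$. With $F=|\gamma_1|$, our trace is at most
$\mcS(|\gamma_0'|,F,F)+\mcS(|\gamma_1'|,F,F)$ in absolute value. By
\eqref{split}, \eqref{Phi} and \eqref{kappa},
\begin{align*}
\mcS(|\gamma_0'|,F,F)&\lle\frac1H\,\mcS(\kappa,F,1)
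\lle\|\gamma\|_1+\frac YH\|\gamma\|_2,\\
\mcS(|\gamma_1'|,F,F)&\lle\frac1H\,\mcS(F,F,1)
\lle\frac{\|\gamma\|_1^2}{H}+\frac YH\|\gamma\|_2^2.
\end{align*}
This proves the first assertion.

If $g'=g$, then $|\gamma_1'|=F$, and we can treat the second sum differently. The
inequality $3abc\leq(ab)^{3/2}+(bc)^{3/2}+(ca)^{3/2}$ for $a,b,c\geq 0$, the
symmetry of $\mcS$ and \eqref{Phi} give
\[
\mcS(F,F,F)\leq\mcS(F^{3/2},F^{3/2},1)\lle\|F\|_{3/2}^3+Y\|F\|_3^3
\lle q^{1/2}\|\gamma\|_2^3+\frac YH\|\gamma\|_2^2.
\]
In the last step we used H\"older's inequality and \eqref{split}.
\end{proof}

\subsection{Proof of Proposition~\ref{propshort}}

If $N\leq q^{3/8}$, we apply \eqref{MV} to $A^3$ and note that
$q+N^3\ll q^{3/4}N$. If $N^2>q/8$, we apply \eqref{MV} to $A^2$. We may thus
assume that $N>q^{3/8}$ and that $Y=N^2$ satisfies $Y\leq q/8$.

By summing over the levels $2^{j/2}V$ with $j\geq 0$, it is enough to prove the
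bound \eqref{short} for the cardinality $R$ of the set
\[
\mcW=\{\chi: V^2\leq|A(\chi)|^2\leq 2V^2\}.
\]
Write $A^2=cB$, with $B$ of length $Y$ and $1\leq c\lle 1$. We apply
Lemma~\ref{lemtrace} with the admissible functions $g=|A|^2$ and
$g'=|A|^4=c^2|B|^2$, and with $U=V^2$ and $U'=V^4$. Here $\|\gamma\|_1\leq N$,
and $\|\gamma\|_2\lle 1$ by \eqref{MV} applied to $B$. Hence
$\mcT\lle N^2/H+N\ll N^4/q$, and \eqref{trace} gives
\[
\frac{RV^4}{q}\lle\frac{N^2}{q}+\frac1{V^2}+\Bigl(\frac{N^4}{qV^8}\Bigr)^{1/3}.
\]
By \eqref{MV}, the left-hand side is also $\lle 1$. Since
$\min(1,z)\leq z^{3/4}$ for $z\geq 0$, we may replace the exponent $1/3$ by
$1/4$. Therefore
\[
R\lle\frac{N^2}{V^4}+\frac{q}{V^6}+\frac{q^{3/4}N}{V^6},
\]
and the second term is at most the third. \qed

\subsection{Proof of Proposition~\ref{proplong}}

We first recall the estimate of Hal\'asz and Montgomery: there is an absolute
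constant $C$ such that, for every polynomial $A$ of length $N$,
\begin{equation}\label{HM}
\sum_{\substack{\chi\mods q\\ |A(\chi)|^2\geq Cq^{1/2}\log q}}|A(\chi)|^2\leq 2N.
\end{equation}
Indeed, let $\Sigma$ be this sum and let $R$ be the number of its terms. By the
P\'olya--Vinogradov inequality, the Gram matrix of the corresponding vectors
$(\chi(n))_{n\leq N}$ has norm at most $N+\frac12CRq^{1/2}\log q$, provided that
$C$ is large enough. Hence $\Sigma\leq N+\Sigma/2$.

By \eqref{MV}, we may assume that $Y=N$ satisfies $Y\leq q/8$. Put $g(\chi)=0$
for the characters occurring in \eqref{HM}, and $g(\chi)=|A(\chi)|^2$ for the
others. The kernels of $g$ and $|A|^2$ differ pointwise by at most
$2N/\varphi(q)\lle 1/H$, so $g$ is admissible. With
$\lambda=\varphi(q)^{-1}\sum_\chi g(\chi)^2=\|\gamma\|_2^2$, we have
\[
R(A,V)\leq\frac{2N}{V^2}+\frac{q\lambda}{V^4}.
\]
It remains to prove that $\lambda\lle Nq^{-1/2}$, and we may suppose that
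$\lambda\geq 2$. There is then a $U$ with $1\leq U\lle q^{1/2}$ such that the set
$\mcW=\{\chi:U\leq g(\chi)\leq 2U\}$ satisfies
\[
\lambda\lle\frac{U}{\varphi(q)}\sum_{\chi\in\mcW}|A(\chi)|^2.
\]
We apply Lemma~\ref{lemtrace} with $g'=g$, $U'=U$ and $B=A$. As
$\|\gamma\|_1\leq(q\lambda)^{1/2}$, it gives
\[
\lambda\lle\frac UH+1+\Bigl(\frac{N\lambda}{H}+q^{1/2}\lambda^{3/2}\Bigr)^{1/3}.
\]
Since $1/H\ll N/q$, it follows that $\lambda\lle Nq^{-1/2}+q^{1/3}$. This is the
required bound, because $N\geq q^{5/6}$. \qed

\section{From divisor sums to inequalities between exponents}

Let $\mcQ$ be a class of moduli which is closed under taking divisors. We say
that $\mcQ$ has \emph{threshold} $\beta\geq 0$ if for every $\beta'>\beta$ there
is a $\delta>0$ such that
\begin{equation}\label{threshold}
\sum_{n\leq N}\chi(n)\ll N^{1-\delta}
\end{equation}
for all primitive characters $\chi$ of modulus $q\in\mcQ$, $q>1$, and all
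$N\geq q^{\beta'}$.

The next lemma reduces our theorems to statements about finitely many real
numbers. Its proof uses a fine smooth partition of unity, as in \cite{FKM}, and a
passage to limiting exponents, as in \cite{TTY}. As in \cite[\S4]{BFKMM}, only
some of the variables are dualized, and the old and new variables are then
treated on an equal footing.

\begin{lemma}\label{lemred}
Let $\mcQ$ have threshold $\beta$. Let $k\geq 2$ and $0<\theta\leq 1/2$ satisfy
$\beta k\theta\leq 1$, and suppose that $\theta$ is not an exponent of
distribution for $d_k$ for the moduli in $\mcQ$. Then there are real numbers
\[
x>1/\theta,\qquad 0<r\leq 1,\qquad s\geq 0,\qquad
0\leq\mu_i\leq\tfrac12,\quad\rho_i\geq0\quad(1\leq i\leq k)
\]
such that
\begin{equation}\label{sys}
\sum_i\mu_i+2s=x,\qquad\sum_i\rho_i+s\leq r,
\end{equation}
and such that for every $i$ and every integer $j\geq 1$ the pair
$(y,\rho)=(j\mu_i,j\rho_i)$ satisfies
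\begin{align}
r&\leq 2\rho+\max(0,1-y),\label{I1}\\
r&\leq 2\rho&&\text{if }\ y/2-\rho>1/4,\label{I2}\\
r&\leq\max(4\rho,\ 6\rho+3/4-2y)&&\text{if }\ 1/4<y\leq 1/2,\label{I3}\\
r&\leq\max(2\rho,\ 4\rho+1/2-y)&&\text{if }\ y>5/6.\label{I4}
\end{align}
Moreover, after renumbering the indices, we have
\begin{equation}\label{good}
\mu_1>0,\qquad\rho_1\leq r\mu_1/x.
\end{equation}
\end{lemma}

\begin{proof}
By assumption there are $\eps>0$ and a sequence of triples $(X,q,a)$, with
$X\to\infty$, $q\in\mcQ$, $q\leq X^{\theta-\eps}$ and $(a,q)=1$, along which
\[
|E_k(X;q,a)|\geq X^{1-o(1)}/q.
\]
Asymptotic notation refers to this sequence, and we pass to subsequences freely.

\smallskip
\emph{Step 1: separation of the variables.} Fix a smooth function $\psi\geq 0$
supported in $[-1,1]$ with $\sum_{j\in\Zz}\psi(t-j)=1$. For $0<\eta\leq 1/10$,
put $W(t)=\psi(\eta^{-1}\log t)$ for $t>0$, and $W(t)=0$ for $t\leq 0$. Define
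\[
d_k^*(n)=\sum_{N_1\cdots N_k\leq X}\ \sum_{n_1\cdots n_k=n}\
\prod_{i=1}^kW\Bigl(\frac{n_i}{N_i}\Bigr),
\]
where each $N_i$ runs over the numbers $\exp(j\eta)$ with $j=0,1,2,\dots$. Then
$0\leq d_k^*\leq d_k$. Moreover $d_k^*(n)=d_k(n)$ for $n\leq X\exp(-k\eta)$, and
$d_k^*(n)=0$ for $n>X\exp(k\eta)$. By the divisor bound, replacing
$d_k(n)\mathbf 1_{n\leq X}$ with $d_k^*(n)$ changes $E_k(X;q,a)$ by at most
$X^{o(1)}(\eta X/q+1)$, uniformly in $\eta$. We choose $\eta=X^{-o(1)}$ so that
this is at most $\frac12|E_k(X;q,a)|$. There are then $X^{o(1)}$ tuples
$(N_1,\dots,N_k)$. By orthogonality of characters, one of them satisfies
\[
\sum_{\substack{\chi\mods q\\ \chi\neq\chi_0}}\ \prod_{i=1}^k|S(N_i,\chi)|
\geq X^{1-o(1)},\qquad\text{where}\quad
S(N,\chi)=\sum_n\chi(n)W\Bigl(\frac nN\Bigr).
\]
If $\chi$ is induced by the primitive character $\chi^*$, M\"obius inversion
gives $|S(N,\chi)|\leq\sum_{c\mid q}|S(N/c,\chi^*)|$. At the cost of a factor
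$d_2(q)^{k+1}$, we may therefore replace $q$ by one of its divisors larger than
$1$, and each $N_i$ by some $N_i/c_i$, so as to have
\begin{equation}\label{large}
\sum_{\substack{\chi\mods q\\ \chi\text{ primitive}}}\
\prod_{i=1}^k|S(N_i,\chi)|\geq X^{1-o(1)}.
\end{equation}
We still have $q\in\mcQ$, $q\leq X^{\theta-\eps}$ and $N_1\cdots N_k\leq X$. Also
$N_i\geq 1/2$, since otherwise $S(N_i,\chi)=0$.

The total variation of $W$ is bounded, so the P\'olya--Vinogradov inequality
gives $S(N_i,\chi)\ll q^{1/2}\log q$. Thus \eqref{large} forces
$X\leq q^{O(1)}$, and we may assume that $X=q^{x+o(1)}$ for a real number
$x>1/\theta$.

\smallskip
\emph{Step 2: selection of a set of characters.} Since $x>\beta k$, we can fix
$\beta'$ with $\beta<\beta'<x/k$. If all $N_i$ are at most $2q^{\beta'}$, we use
the trivial bound $S(N_i,\chi)\ll N_i$ for each $i$. Otherwise we use
\eqref{threshold} and partial summation for the largest $N_i$, and the trivial
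bound for the others. In both cases there is a fixed $\delta>0$ such that, for
every primitive $\chi$,
\begin{equation}\label{pointwise}
\prod_{i=1}^k|S(N_i,\chi)|\ll X^{1-\delta}.
\end{equation}

The characters for which some $|S(N_i,\chi)|$ is smaller than $X^{-2}$ contribute
$O(1)$ to \eqref{large}. We split the others dyadically according to the sizes of
the $k$ sums. Along a subsequence, this gives real numbers $0\leq r\leq 1$ and
$v_1,\dots,v_k$, and a set $\mcW$ of $q^{r+o(1)}$ primitive characters which
contributes at least $X^{1-o(1)}$ to \eqref{large}, such that
\[
X^{-2}\leq|S(N_i,\chi)|=N_i^{1/2}q^{v_i+o(1)}\qquad(\chi\in\mcW,\ 1\leq i\leq k).
\]
By \eqref{pointwise} we have $r>0$. Since $N_1\cdots N_k\leq X$, we also have
\begin{equation}\label{rv}
r+\sum_iv_i\geq x/2.
\end{equation}

\smallskip
\emph{Step 3: Poisson summation in the long variables.} If $N_i\leq q^{1/2}$,
then $S(N_i,\chi)=M_i^{1/2}A_i(\chi)$, where $A_i$ is a polynomial of length
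$M_i=2N_i$. If $N_i>q^{1/2}$, the Poisson formula gives, for primitive $\chi$,
\[
|S(N_i,\chi)|=\frac{N_i}{q^{1/2}}\Bigl|\sum_{m\neq0}\overline\chi(m)
\int W(t)\exp\Bigl(-\frac{2\pi imN_it}{q}\Bigr)dt\Bigr|.
\]
The integral is at most $1$ in absolute value, and it is
$O_j((\eta|m|N_i/q)^{-j})$ for every $j\geq 0$. As $\eta=q^{-o(1)}$, we can
truncate the sum at $|m|\leq M_i$, for some $M_i=q^{1+o(1)}/N_i$, with a total
error $O(X^{-3})$. We have $M_i\geq 1$, because $|S(N_i,\chi)|\geq X^{-2}$ on
$\mcW$. Separating the two signs of $m$ and conjugating, we obtain
\[
|S(N_i,\chi)|\leq q^{o(1)}N_i^{1/2}\max\bigl(|A_i^+(\chi)|,|A_i^-(\chi)|\bigr)
\qquad(\chi\in\mcW),
\]
where $A_i^\pm$ are polynomials of length $M_i$.

We replace $\mcW$ by a subset of proportion at least $2^{-k}$ on which the sign
giving each maximum is constant. In all cases we then have polynomials $A_i$ such
that
\[
|A_i(\chi)|\geq q^{v_i+o(1)}\qquad(\chi\in\mcW),
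\]
whose lengths satisfy $1\leq M_i\leq q^{o(1)}\min(N_i,q^{1/2})$. Along a
subsequence $M_i=q^{\mu_i+o(1)}$, with $0\leq\mu_i\leq1/2$ and
$\sum_i\mu_i\leq x$. Put
\[
\rho_i=\frac{\mu_i}{2}-v_i,\qquad s=\frac12\Bigl(x-\sum_i\mu_i\Bigr).
\]
Then $s\geq 0$, and $\rho_i\geq 0$ since $|A_i|\leq M_i^{1/2}$. The relations
\eqref{sys} follow from \eqref{rv}.

\smallskip
\emph{Step 4: the inequalities.} Up to a factor $q^{o(1)}$, the power $A_i^j$ is
a polynomial of length $q^{y+o(1)}$, whose absolute value on $\mcW$ is at least
$q^{y/2-\rho+o(1)}$. Hence \eqref{I1}, \eqref{I2}, \eqref{I3} and \eqref{I4}
follow from \eqref{MV}, \eqref{HM}, Proposition~\ref{propshort} and
Proposition~\ref{proplong}, respectively.

Finally, suppose that no index satisfies \eqref{good}. Then $\rho_i\geq r\mu_i/x$
for all $i$, with strict inequality if $\mu_i>0$. Since $x>2\geq 2r$, we also
have $s\geq 2rs/x$, with strict inequality if $s>0$. By \eqref{sys}, at least one
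of $\mu_1,\dots,\mu_k,s$ is positive. Adding these inequalities gives
$\sum_i\rho_i+s>r$, which contradicts \eqref{sys}.
\end{proof}

We record the thresholds that we shall use. Burgess \cite{Bu1,Bu2} proved that,
for primitive $\chi$ modulo $q>1$,
\[
\sum_{n\leq N}\chi(n)\ll_{\ell,\eps}N^{1-1/\ell}q^{(\ell+1)/(4\ell^2)+\eps}
\]
for $\ell=3$ and all $q$, and for every $\ell\geq 1$ if $q$ is cube-free. So the
class of all moduli has threshold $1/3$, and the class of cube-free moduli has
threshold $1/4$.

Under the hypothesis of Theorem~\ref{thmk}\,(3), fix $\sigma_1$ with
$\sigma_0<\sigma_1<1$. Littlewood's classical argument, based on the
Borel--Carath\'eodory and three circles theorems, gives
$L(s,\chi)\ll_\eps(q(1+|\Im s|))^\eps$ for $\Re s\geq\sigma_1$. Perron's formula
then gives $\sum_{n\leq N}\chi(n)\ll_\eps N^{\sigma_1}(qN)^\eps$. In this case
the class of all moduli has threshold $0$.

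\section{The five-fold divisor function: proof of Theorem~\ref{thm5}}

Suppose that the theorem is false. We apply Lemma~\ref{lemred} to the class of
all moduli, with $k=5$, $\theta=16/35$ and $\beta=1/3$. Thus $x>35/16$. As
before we put $v_i=\mu_i/2-\rho_i$, so that \eqref{sys} gives
$r+\sum_iv_i\geq x/2$.

We first locate $r$. By \eqref{I1} with $j=2$, we have $r+4v_i\leq 1$ for each
$i$. Hence the sum of any four of the $v_i$ is at most $1-r$, and so
\begin{equation}\label{rupper}
v_i\geq\frac x2-1>\frac3{32}\quad(1\leq i\leq 5),\qquad r\leq 1-4v_1<\frac58.
\end{equation}
If $\mu_i>0$, put $j_i=\lfloor1/\mu_i\rfloor$. Then $j_i\geq 2$, so
$2/3<j_i\mu_i\leq 1$. For $(y,\rho)=(j_1\mu_1,j_1\rho_1)$, the inequality
\eqref{good} gives $2\rho\leq 2ry/x<r$. By \eqref{I2}, this implies
\[
y\Bigl(\frac12-\frac rx\Bigr)\leq\frac y2-\rho\leq\frac14.
\]
As $y>2/3$, we conclude that
\begin{equation}\label{rlower}
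r>\frac x8>\frac14.
\end{equation}

Next, we have $\mu_i>1/4$ for every $i$. Otherwise \eqref{I1} with $j=4$ and
\eqref{rupper} would give $r\leq1-8v_i<1/4$. We also have $\rho_i>0$ for every
$i$, since otherwise \eqref{I2} with $j=j_i$ would give $r\leq0$.

Let $t$ be the number of indices with $\rho_i\geq r/4$. The five numbers $\rho_i$
are positive and their sum is at most $r$, so $t\leq 3$. For each of the
remaining $5-t$ indices, \eqref{I3} with $j=1$ gives
\[
r\leq6\rho_i+\frac34-2\mu_i.
\]
By \eqref{sys}, the sum of the $\rho_i$ over these indices is at most $r-s-tr/4$,
and the sum of the $\mu_i$ is at least $x-2s-t/2$. Therefore
\[
(5-t)r\leq 6\Bigl(r-s-\frac{tr}4\Bigr)+\frac{3(5-t)}4-2\Bigl(x-2s-\frac t2\Bigr).
\]
Since $s\geq0$ and $x>35/16$, this yields
\[
\Bigl(\frac t2-1\Bigr)r<\frac t4-\frac58.
\]
For $t=0$ and $t=1$ this says $r>5/8$ and $r>3/4$ respectively, contrary to
\eqref{rupper}. For $t=2$ it says $0<-1/8$. For $t=3$ it says $r<1/4$, contrary
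to \eqref{rlower}. Every case is impossible, and Theorem~\ref{thm5} follows. \qed

\section{Divisor functions of higher order: proof of Theorem~\ref{thmk}}

In parts (1), (2) and (3) we take $\beta=1/3$, $1/4$ and $0$, respectively. In
each case the asserted exponent $\theta$ satisfies $\theta\leq4/9$ and
$\beta k\theta\leq1$. If the assertion is false, then Lemma~\ref{lemred} applies,
and $x>9/4$.

We use only the index $i=1$, and we write $\mu=\mu_1$. By \eqref{good}, every
pair $(y,\rho)=(j\mu,j\rho_1)$ satisfies
\begin{equation}\label{rho}
\rho<\frac{4ry}{9}.
\end{equation}
Inserting this into \eqref{I1}, we find that
\begin{equation}\label{gap}
\text{no multiple of $\mu$ lies in $[1,9/8]$,}
\end{equation}
and that
\begin{equation}\label{rsmall}
r<\frac{9(1-y)}{9-8y}\qquad\text{for every positive multiple $y\leq1$ of $\mu$.}
\end{equation}
There are two cases, according to the size of $\mu$.

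\begin{itemize}
\item Suppose that $\mu\leq1/4$ or $\mu\geq1/3$. Then some multiple $y$ of $\mu$
lies in $[1/3,1/2]$. This is clear if $\mu\leq1/6$, and otherwise we take
$y=2\mu$ or $y=\mu$. By \eqref{gap} we have $3y>9/8$, that is, $y>3/8$. By
\eqref{rho} we have $4\rho<r$, so \eqref{I3} and \eqref{rho} give
\[
\Bigl(\frac{8y}3-1\Bigr)r>2y-\frac34=\frac34\Bigl(\frac{8y}3-1\Bigr).
\]
Hence $r>3/4$. On the other hand, the right-hand side of \eqref{rsmall} is a
decreasing function on $[0,1]$, equal to $3/4$ at the point $3/4$. Applying
\eqref{rsmall} to the multiple $2y\in(3/4,1]$ gives $r<3/4$, a contradiction.

\item Suppose that $1/4<\mu<1/3$. By \eqref{gap} we have $4\mu>9/8$, so the
multiple $y=3\mu$ satisfies $5/6<27/32<y<1$. By \eqref{rho} we have $2\rho<r$, so
\eqref{I4} and \eqref{rho} give
\[
r>\frac{9(y-1/2)}{16y-9}.
\]
Together with \eqref{rsmall}, this implies
\[
0<(16y-9)(1-y)-\Bigl(y-\frac12\Bigr)(9-8y)=-\frac12(4y-3)^2,
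\]
which is again a contradiction.
\end{itemize}
This proves Theorem~\ref{thmk}. \qed

\end{document}
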